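\documentclass{article}
\usepackage[totalwidth=15cm,totalheight=23cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Hy}{\mathbb H}
\newcommand{\C}{\mathcal C}
\newcommand{\oh}{\bar h}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\tr}{tr}

\title{The equivariant Minkowski problem\\ for area measures of every order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma_\tau$ be an affine deformation of a uniform lattice $\Gamma$ of
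isometries of $\Hy^d$. Bonsante and Fillastre proved that every
$\Gamma$-invariant Radon measure is the area measure of order $d$ of exactly one
$\Gamma_\tau$-invariant future convex set of Minkowski space.

We extend this theorem to every order $1\le k\le d$, with no assumption on the
measure. For $k<d$ there are not enough convex sets, and the solution is a
$k$-convex support function. When $2\le k\le d/2$ it may be equal to $-\infty$
on a set carrying the whole measure, and the main difficulty is uniqueness. We
deduce it from a lower bound for the area measure of the maximum of two
$k$-convex functions. The same bound gives uniqueness in the Dirichlet problem
for the Euclidean $k$-Hessian equation with arbitrary measure data.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $d\ge2$ and let $\Hy^d$ be the future unit hyperboloid of Minkowski space
$\R^{d,1}$, with induced metric $g$. A future convex set $K$ having a support
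plane in every space-like direction is called \emph{F-convex}. It is determined
by its support function $\oh:\Hy^d\to\R$. If $\oh$ is smooth, the radii of
curvature of $K$ are the eigenvalues of
\[
W(\oh)=\nabla^2\oh-\oh\,g ,
\]
and the \emph{area measure of order $k$} of $K$ is
\begin{equation}\label{eq:Sk}
S_k(\oh)=\tbinom dk^{-1}\sigma_k(W(\oh))\,\dd\Hy^d ,
\end{equation}
where $\sigma_k$ is the $k$-th elementary symmetric function of the eigenvalues.
Fillastre and Veronelli \cite{FV16} defined these measures for all F-convex
sets. Prescribing $S_d$ is the Minkowski problem, prescribing $S_1$ is the
Christoffel problem, and the other orders make up the Christoffel--Minkowski
problem.

Fix a uniform lattice $\Gamma<\mathrm{SO}^+(d,1)$ and a cocycle
$\tau:\Gamma\to\R^{d,1}$, that is, $\tau_{\alpha\beta}=\tau_\alpha+\alpha\tau_\beta$.
An F-convex set is \emph{$\tau$-convex} if it is invariant under all the maps
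$p\mapsto\gamma p+\tau_\gamma$. Equivalently, its support function is
\emph{$\tau$-equivariant}:
\[
\oh(\gamma x)=\oh(x)+\langle\tau_\gamma,\gamma x\rangle_-\qquad(\gamma\in\Gamma,\ x\in\Hy^d).
\]
Bonsante and Fillastre \cite[Theorem 1.1]{BF17} proved that $S_d$ is a bijection
from $\tau$-convex sets to $\Gamma$-invariant Radon measures. Smooth data had
been treated by Oliker and Simon \cite{OS83} for $\tau=0$, and by Barbot,
B\'eguin and Zeghib \cite{BBZ11} for $d=2$. Recently Ablondi \cite{Abl26}
defined area measures of all orders for any proper convex cone, and extended the
theorem on $S_d$ to divisible cones. The equation for $S_1$ is linear and is
studied in \cite{FV16}. We do not know of a result for general measures when
$1<k<d$, and this is the subject of the present paper.

For $k<d$ the class of convex sets must be enlarged, since their measures $S_k$
never have atoms (Remark~\ref{rk:class}). As in the smooth theory on the sphere
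\cite{GMZ06}, we use the class of functions on which the equation is elliptic.

\begin{definition}\label{def:kconvex}
A smooth function $\oh$ on an open subset of $\Hy^d$ is \emph{$k$-convex} if
$\sigma_l(W(\oh))\ge0$ for $1\le l\le k$. A locally integrable function is
\emph{$k$-convex} if it is locally an $L^1$ limit of smooth $k$-convex functions.
\end{definition}

Functions that agree almost everywhere are identified. The $d$-convex functions
on $\Hy^d$ are exactly the support functions of F-convex sets. We will see that
\eqref{eq:Sk} extends uniquely to a map from $k$-convex functions to Radon
measures which is continuous for $L^1_\loc$ and weak convergence. On F-convex
sets it is the area measure of \cite{FV16}, because the latter is weakly
continuous too \cite[Section 2]{BF17}.

\subsection{Main results}

\begin{theorem}\label{thm:main}
Let $1\le k\le d$, let $\Gamma$ be a uniform lattice and let $\tau$ be a cocycle.
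For every $\Gamma$-invariant Radon measure $\mu$ on $\Hy^d$ there is a unique
$\tau$-equivariant $k$-convex function $\oh_\mu$ such that $S_k(\oh_\mu)=\mu$.

If $\mu\le\mu'$, then $\oh_\mu\ge\oh_{\mu'}$. The map $\mu\mapsto\oh_\mu$ is a
homeomorphism for the weak and $L^1_\loc$ topologies.
\end{theorem}

For $k=d$ we recover the theorem of Bonsante and Fillastre, which is not used in
the proof. For convex sets we get the following equivariant counterpart of the
Alexandrov--Fenchel--Jessen theorem.

\begin{corollary}
Let $K,K'$ be $\tau$-convex sets and $1\le k\le d$. If $S_k(K)\le S_k(K')$, then
$K'\subset K$. In particular each of the measures $S_1(K),\dots,S_d(K)$
determines $K$.
\end{corollary}

Moreover $\mu$ is the $k$-th area measure of a $\tau$-convex set if and only if
$\oh_\mu$ is $d$-convex. We do not give an explicit condition on $\mu$ for this
to happen.

\subsubsection{Hessian equations with measure data}

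Replacing $W(\oh)$ by the Hessian $D^2u$ on an open subset of $\R^d$, one obtains
the $k$-convex functions and the Hessian measures $\mu_k[u]$ of Trudinger and
Wang \cite{TW97,TW99}. Uniqueness in Theorem~\ref{thm:main} comes from a local
statement that holds in both settings. We write $\mu\wedge\mu'$ for the largest
measure below $\mu$ and $\mu'$.

\begin{theorem}\label{thm:max}
Let $2\le k\le d$. If $u,v$ are $k$-convex on an open subset of $\Hy^d$, then
\[
S_k(\max(u,v))\ge S_k(u)\wedge S_k(v).
\]
The same inequality holds for $\mu_k$ on open subsets of $\R^d$.
\end{theorem}

\begin{theorem}\label{thm:euclid}
Let $2\le k\le d$, and let $u,v$ be $k$-convex on a bounded open set
$O\subset\R^d$, with $\mu_k[u]\le\mu_k[v]$. Suppose that for every $t>0$ we have
$v\le u+t$ outside a compact subset of $O$. Then $v\le u$. In particular, for
any Radon measure $\mu$, the equation $\mu_k[u]=\mu$ has at most one solution
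with given continuous boundary values.
\end{theorem}

Trudinger and Wang proved this uniqueness for $k>d/2$, where $k$-convex
functions are continuous, and for measures that vanish on sets of zero capacity
\cite{TW97,TW99,TW02}. As far as we know, the case of a general measure with
$2\le k\le d/2$ was open. For $k=1$, the inequality of Theorem~\ref{thm:max} is
a form of Kato's inequality for measures \cite{BP04}. For the complex
Monge--Amp\`ere operator it is false: the functions
$\log\max(|z_1|^a,|z_2|^{1/a})$, $a>0$, all have the same Dirac mass, and the
maximum of two distinct ones has a smaller mass.

\subsection{Outline of the paper}

In Section~\ref{sec:measures} we construct $S_k$. The integral estimates and the
proof of weak continuity are adapted from \cite{TW99}. We give the proofs
because our operator has variable coefficients.

Section~\ref{sec:max} contains the proof of Theorem~\ref{thm:max}. Where $u$ and
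$v$ are finite we use a monotone convergence argument in the manner of Bedford
and Taylor \cite{BT82}. The new part concerns the set where $z=u+v$ is $-\infty$.
The quotient $u/z$ has finite energy for the operator linearized at $z$; such
quotients are a classical tool for uniqueness \cite{DS87}. On the other hand
$\log|z|$ runs through a whole half-line near a pole. Hence at almost every pole
there are scales at which the energy is negligible. The linearized operator is
degenerate, so this does not yet say that $u/z$ is almost constant. We remove
the degeneracy in $k-1$ steps, each using a monotonicity formula like the one
for stationary varifolds \cite{All72}.

In Section~\ref{sec:equiv} we deduce the other theorems. Existence is proved by
Perron's method. It cannot be reduced to solving the smooth problem for all
smooth data, since for $k=d\ge3$ this is not always possible
\cite[Section 3.7]{BF17}. Instead we obtain local $C^{1,1}$ solutions from the
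isometry group, an idea from \cite{BT76}. The appendix deals with smooth
approximation.

\subsection{Notations}

We write $B(x,r)$ for open Euclidean balls, $B_r=B(0,r)$, and $\fint$ for mean
values. For symmetric matrices $A:B=\tr(AB)$, and $A[l]$ means that $A$ is
repeated $l$ times. For $k=1$, Theorem~\ref{thm:main} follows by inverting
$d-\Delta$ on $\Hy^d/\Gamma$. So from now on $2\le k\le d$.

\section{Area measures of $k$-convex functions}\label{sec:measures}

\subsection{Background}

Let $\lambda=\sqrt{1-|x|^2}$ on the unit ball, and to $\oh$ associate
$h(x)=\lambda\,\oh((x,1)/\lambda)$. In this chart $D^2h=\lambda W(\oh)$ and
$\dd\Hy^d=\lambda^{-d-1}\dd x$ \cite[Section 2.1]{BF17}. The constant $-1$
corresponds to $\omega=-\lambda$. So $G=D^2\omega$ equals $\lambda g$, its
determinant is $\lambda^{-d-2}$, and the eigenvalues of $W(\oh)$ are those of
$G^{-1}D^2h$. The Euclidean setting corresponds to $\omega=|x|^2/2$. In Sections
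\ref{sec:measures} and \ref{sec:max}, $\omega$ is one of these two functions, up
to an affine change of variable and a positive factor. Constants may depend on
$d$ and on bounds for $G$, $G^{-1}$ and $DG$.

Let $\mathcal D$ be the mixed discriminant, with $\mathcal D(A[d])=\det A$. Define
numbers $s$ and symmetric matrices $T$ by
\[
s(A_1,\dots,A_l)=\mathcal D(A_1,\dots,A_l,G[d-l]),\qquad
T(A_1,\dots,A_l):B=s(B,A_1,\dots,A_l).
\]
Put $s_l(A)=s(A[l])=\binom dl^{-1}\sigma_l(G^{-1}A)\det G$, $s_{-1}=0$ and
$T_l(A)=T(A[l])$. We abbreviate $s_l(D^2u)$ and $T_l(D^2u)$ to $s_l(u)$ and
$T_l(u)$. Thus
\[
S_k(\oh)=\lambda\,s_k(h)\,\dd x,
\]
and a smooth $u$ is $k$-convex if $D^2u$ lies at each point in
$\C_k=\{A: s_l(A)\ge0\text{ for }1\le l\le k\}$.

By \cite{Gar59}, $\C_k$ is a closed convex cone containing the nonnegative
matrices, $s_k^{1/k}$ is concave on it, and $s(A_1,\dots,A_l)\ge0$ if
$A_i\in\C_k$ and $l\le k$. So $T(A_1,\dots,A_l)\ge0$ for $l\le k-1$. As
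$T_l(A):G=s_l(A)$ and $s_2(A)\ge0$, we get
\[
|T_l(A)|\le Cs_l(A)\quad(l\le k-1),\qquad |A|\le Cs_1(A)\qquad\text{for }A\in\C_k .
\]
If the $A_i$ are Hessians, then $T(A_1,\dots,A_l)$ is divergence free, being a
polarized cofactor matrix. Hence for smooth $k$-convex $u,w$ and
$\eta\in C_c^\infty$,
\begin{equation}\label{eq:parts}
\int\eta\,(s_k(w)-s_k(u))=\int(w-u)\,T_{u,w}:D^2\eta,\qquad
T_{u,w}=\sum_{i=0}^{k-1}T(D^2u[i],D^2w[k-1-i]),
\end{equation}
and $0\le T_{u,w}\le T_{k-1}(u+w)$.

A $k$-convex function is a subsolution of the uniformly elliptic operator
$s_1(u)=\dive(T_0Du)=T_0:D^2u$. The local maximum principle and the weak Harnack
inequality \cite[Theorems 9.20 and 8.18]{GT01} pass to $L^1$ limits, and give
\begin{equation}\label{eq:harnack}
\sup_{B(x,r)}u\le C\fint_{B(x,2r)}u_+,\qquad
\fint_{B(x,r)}|u|\le C\,\Big|\sup_{B(x,r)}u\Big|\quad\text{if $u\le0$ on $B(x,2r)$.}
\end{equation}
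We always use the upper semicontinuous representative
$u(x)=\lim_{r\to0}\operatorname{ess\,sup}_{B(x,r)}u$. By \eqref{eq:harnack},
each point where it is finite is a Lebesgue point. By Lemma~\ref{lem:approx},
$k$-convexity is preserved by maxima and by $L^1_\loc$ limits, and decreasing
smooth approximations exist on relatively compact sets.

\subsection{Two algebraic inequalities}

Inequality (a) below is the one behind the gradient estimates of \cite{TW99}.
Inequality (b) will only be used in Section~\ref{sub:blow}.

\begin{lemma}\label{lem:alg}
Let $A\in\C_k$, $1\le l\le k-1$, $\xi\in\R^d$ and $|\xi|_G^2=G^{-1}\xi\cdot\xi$.
\begin{enumerate}
\item[(a)] $T_{l-1}(A)\xi\cdot AG^{-1}\xi\ge-\frac{d-k}{d(k-l)}\,s_l(A)\,|\xi|_G^2$.
\item[(b)] For every $\delta>0$ there is $C_\delta=C(d,\delta)$ such that
\[
(d-l)\,T(\xi\otimes\xi,A[l-1])\le
\Big(T_{l-1}(A)\xi\cdot\xi+\delta\big(s_{l-2}(A)+s_{l-1}(A)\big)|\xi|_G^2
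+C_\delta T_l(A)\xi\cdot\xi\Big)G^{-1}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $G=I$ and that $A=\operatorname{diag}(a_1,\dots,a_d)$ is
interior to $\C_k$. Let $\sigma_m=\sigma_m(A)$, and let $\sigma_m^i$ and
$\sigma_m^{ij}$ be the same functions with $a_i$, or $a_i$ and $a_j$, omitted.
Then $(m+1)\binom d{m+1}T_m(A)=\operatorname{diag}(\sigma^i_m)$, so
$\sigma_m^i\ge0$ for $m\le k-1$.

(a) Only the indices with $a_i=-b<0$ matter. For these, $\sigma_m>0$ reads
$\sigma_m^i>b\sigma_{m-1}^i$, for $m\le k$. By Newton's inequalities
$\frac m{d-m}\,\sigma^i_m/\sigma^i_{m-1}$ is nonincreasing in $m\le k$. Therefore
\[
b\sigma^i_{l-1}\le\frac{l(d-k)}{k(d-l)}\,\sigma_l^i
=\frac{l(d-k)}{k(d-l)}\,(\sigma_l+b\sigma^i_{l-1}).
\]
This rearranges to $b\sigma_{l-1}^i\le\frac{l(d-k)}{d(k-l)}\sigma_l$, which is (a).

(b) Let $|\xi|=1$, let $b=\max(0,-\min a_i)$, and let $B$ be the restriction of
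the form $A$ to $\xi^\perp$. Its eigenvalues $\beta_p$ are at least $-b$. The
number $T_m(A)\xi\cdot\xi$ is a fixed positive multiple of $\sigma_m(B)$, so $B$
lies in the cone $\C_{k-1}$ of $\xi^\perp$. The matrix $T(\xi\otimes\xi,A[l-1])$
vanishes on $\xi$ and has trace $T_{l-1}(A)\xi\cdot\xi$. Up to a common factor,
its other eigenvalues are
\[
\sigma_{l-1}^p(B)=\sigma_{l-1}(B)-\beta_p\sigma^p_{l-2}(B)\le\sigma_{l-1}(B)+Cb\,\sigma_{l-2}(B),
\]
and their sum is $(d-l)\sigma_{l-1}(B)$. This proves (b) if $l=1$ or $b=0$.
Otherwise we have to bound $b\,T_{l-2}(A)\xi\cdot\xi$. As the $T_m(A)$ are
diagonal, it suffices to show, for each $j$ and $\delta<1$, that
\begin{equation}\label{eq:alg1}
b\sigma^j_{l-2}\le C\delta(\sigma_{l-2}+\sigma_{l-1})+C\delta^{-2}\sigma_l^j .
\end{equation}
We first prove
\begin{equation}\label{eq:alg2}
b^3\sigma^j_{l-2}\le(2l+2)\max(b,a_j)\,\sigma_l^j .
\end{equation}
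Let $a_i=-b$. For $j=i$ we already know that $\sigma_l^i\ge b^2\sigma^i_{l-2}$.
Let $j\ne i$. From $\sigma_m^j\ge0$ we get
$\sigma_m^{ij}\ge b\sigma_{m-1}^{ij}>0$ for $1\le m\le l$, and so
$\sigma^j_{l-2}\le\sigma^{ij}_{l-2}$. If
$\sigma_l^{ij}\ge(1+\frac1{2l})b\sigma_{l-1}^{ij}$, then
$\sigma_l^j=\sigma_l^{ij}-b\sigma_{l-1}^{ij}\ge\frac{b^2}{2l}\sigma_{l-2}^{ij}$.
If not, Newton's inequality
$\sigma^{ij}_{l+1}\sigma^{ij}_{l-1}\le\frac l{l+1}(\sigma_l^{ij})^2$ gives
$\sigma_{l+1}^{ij}\le\frac{2l+1}{2l+2}b\sigma_l^{ij}$, whence
\[
0\le\sigma_{l+1}=a_j\sigma_l^j+\sigma^{ij}_{l+1}-b\sigma_l^{ij}
\le a_j\sigma_l^j-\frac{b^3}{2l+2}\sigma^{ij}_{l-2}.
\]
In both cases \eqref{eq:alg2} holds. Now \eqref{eq:alg1} follows from
$\sigma_{l-2}^j\le C\sigma_{l-2}$ if $b\le\delta$, from
$a_j\sigma^j_{l-2}\le\sigma_{l-1}$ if $b\le\delta a_j$, and from \eqref{eq:alg2}
in the remaining case.
\end{proof}

\subsection{Integral estimates and weak continuity}

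\begin{lemma}\label{lem:int}
Let $u,z$ be smooth and $k$-convex on $B_2$, with $L^1$ norms at most $1$. Then
\[
\int_{B_1}\big(|D^2u|+s_k(u)\big)\le C,\qquad
\int_{B_1}(1+|u|+|Du|)^{k-l+1/d}\,s_l(z)\le C\quad(0\le l\le k-1).
\]
\end{lemma}

\begin{proof}
The integrals below are over balls between $B_1$ and $B_2$, which shrink at each
of finitely many steps. Since $\int\eta s_1(u)=\int u\,T_0:D^2\eta$, the Hessian
of $u$ is bounded in $L^1$. By interpolation so is
$V=V_u=(1+u^2+|Du|_G^2)^{1/2}$. We have $DV=V^{-1}D^2u\,G^{-1}Du+O(V)$.

If $1\le l\le k-1$ and $0\le q\le k-l+1/d$, then $q(d-k)<d(k-l)$, and
Lemma~\ref{lem:alg}(a) gives
\[
\dive\big(V^qT_{l-1}(u)Du\big)\ge cV^qs_l(u)-CV^{q+1}s_{l-1}(u),\qquad c>0 .
\]
This is also true for $(l,q)=(k,0)$. Integrating against a cutoff, we get for
$r<r'$
\begin{equation}\label{eq:step}
\int_{B_r}V^qs_l(u)\le C_{r,r'}\int_{B_{r'}}V^{q+1}s_{l-1}(u).
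\end{equation}
Take $l=1$ and $q\le k-1$. As $|D(V^{q+1})|\le C(V^qs_1(u)+V^{q+1})$, the Sobolev
inequality turns a bound for $V$ in $L^{q+1}$ into a bound in
$L^{(q+1)d/(d-1)}$. Starting from $q=0$ we reach the exponent
$kd/(d-1)>k+1/d$. Induction on $l$ in \eqref{eq:step} now gives the lemma when
$z=u$. In general, use $V_u\le V_{u+z}+V_z$ and $s_l(z)\le s_l(u+z)$.
\end{proof}

In particular, $k$-convex functions bounded in $L^1_\loc$ form a precompact set
in $L^1_\loc$. Scaling gives the following. If $\fint_{B_{2R}}|u-\alpha|\le a$
and $\fint_{B_{2R}}|z-\beta|\le a$ for some constants $\alpha,\beta$, then
\begin{equation}\label{eq:scaled}
\int_{B_R}|Du|^q s_l(z)\le CR^{d-2l-q}a^{l+q}\qquad(0\le l\le k,\ 0\le q\le k-l),
\end{equation}
where $C$ depends on $d$ and on bounds for $G$, $G^{-1}$ and $R\,DG$.

\begin{lemma}\label{lem:small}
Let $u_n,v_n,z_n$ be smooth $k$-convex functions, bounded in $L^1_\loc$, such that
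$\phi_n=u_n-v_n\to0$ in $L^1_\loc$. Then $\phi_n\,s_l(z_n)\to0$ in $L^1_\loc$ for
$0\le l\le k-1$. Here $\omega$ may depend on $n$, with locally uniform bounds.
\end{lemma}

\begin{proof}
We use induction on $l$, the case $l=0$ being the hypothesis. Let $t>0$, let
$\eta\ge0$ be a cutoff and let $V=V_{u_n}+V_{v_n}+V_{z_n}$. Then
\begin{align*}
\int\eta\,(|\phi_n|-t)_+\,s_l(z_n)
&=-\int T_{l-1}(z_n)Dz_n\cdot D\big(\eta(|\phi_n|-t)_+\big)\\
&\le C\int_{\operatorname{supp}\eta\,\cap\{|\phi_n|>t\}}V^2s_{l-1}(z_n).
\end{align*}
By induction, the last domain has $s_{l-1}(z_n)\dd x$-measure tending to $0$.
Lemma~\ref{lem:int} bounds $V$ in $L^{2+1/d}$ for this measure, so the integral
tends to $0$. Finally $\int\eta\,t\,s_l(z_n)\le Ct$, and $t$ is arbitrary.
\end{proof}

\begin{proposition}\label{prop:weak}
Let $u,w$ be $k$-convex, and let $u_n\to u$, $w_n\to w$ in $L^1_\loc$ be smooth
$k$-convex approximations.
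\begin{enumerate}
\item[(a)] The measures $s_k(u_n)\dd x$ converge weakly to a measure $\mu_k[u]$
which depends only on $u$. It depends continuously on $u\in L^1_\loc$.
\item[(b)] Suppose that $D^2\omega_n\to D^2\omega$ in $C^1_\loc$, with $D^2\omega$
constant. If $v_n$ is $k$-convex for $\omega_n$ and $v_n\to v$ in $L^1_\loc$,
then $v$ is $k$-convex for $\omega$, and $\mu_k[v_n]\to\mu_k[v]$ weakly.
\item[(c)] The matrices $(w_n-u_n)T_{u_n,w_n}\dd x$ converge weakly to a measure
$Q$ which depends only on $u,w$, and
$\int\eta\,\dd(\mu_k[w]-\mu_k[u])=\int D^2\eta:\dd Q$ for $\eta\in C_c^\infty$.
If $w=\max(u,v+t\omega)$ with $v$ $k$-convex and $t>0$, then
$G:Q\ge t^{k-1}(w-u)\det G\,\dd x$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) By \eqref{eq:parts} and Lemma~\ref{lem:small}, $\int\eta\,s_k(u_n)$ is a
Cauchy sequence. Interlacing two approximations shows that the limit depends
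only on $u$. Continuity follows by a diagonal argument.

(b) By (a) we may assume that $v_n$ is smooth. The distance from $D^2v_n$ to the
cone of $\omega$ is $o(1)|D^2v_n|$, which tends to $0$ in $L^1_\loc$. So the
mollifications $v^\delta$ of $v$ are $k$-convex for $\omega$. On a given compact
set, $v^\delta+\delta|x|^2$ is $k$-convex for $\omega_n$ when $n$ is large. Let
$\delta=\delta_n\to0$ slowly, and compare this function with $v_n$ using
\eqref{eq:parts} and Lemma~\ref{lem:small}.

(c) For $e\in\R^d$, the function $T_{u_n,w_n}e\cdot e$ is a sum of polarizations
of $s_k$ evaluated at $u_n$, $w_n$ and $\frac12(e\cdot x)^2$. By (a),
$T_{u_n,w_n}\dd x$ converges weakly. By Lemma~\ref{lem:small}, replacing the
factor $w_n-u_n$ by $w_m-u_m$ makes an error that tends to $0$ in $L^1_\loc$ as
$m,n\to\infty$. Hence $Q$ exists. It is independent of the approximations by
interlacing, and \eqref{eq:parts} passes to the limit.

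For the last claim let $w_n$ be the regularized maximum $\max_{1/n}$ of $u_n$ and
$v_n+t\omega$ (see the appendix). Then $w_n\ge u_n$. Where
$v_n+t\omega>u_n+1/n$ we have
$G:T_{u_n,w_n}\ge s_{k-1}(v_n+t\omega)\ge t^{k-1}\det G$.
\end{proof}

In the hyperbolic setting we put $S_k(\oh)=\lambda\,\mu_k[h]$. As a limit of the
measures \eqref{eq:Sk}, it does not depend on the chart.

\begin{remark}\label{rk:class}
A convex $h$ is locally Lipschitz, so \eqref{eq:scaled} gives
$\mu_k[h](B(x,r))\le Cr^{d-k}$. Thus Theorem~\ref{thm:main} cannot hold within
convex sets if $k<d$. If $k\le d/2$ and $\mu_k[h]$ has an atom at $x$, then
\eqref{eq:scaled} and \eqref{eq:harnack} bound
$\sup_{B(x,2r)}h-\sup_{B(x,r)}h$ below by a positive constant for small $r$. So
$h(x)=-\infty$, and unbounded functions are needed too.
\end{remark}

\subsection{Some classical results on Hessian equations}

We quote two results in the Euclidean setting. If $k>d/2$ and $a=2-d/k$, the
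$C^a(B_R)$ seminorm of a $k$-convex function $u$ is at most
$CR^{-a}\fint_{B_{2R}}|u|$ \cite[Section 2]{TW99}. If $k\le d/2$, and $u\le0$ is
$k$-convex on $B(x,3R)$ with $\mu_k[u]=0$, then
$|u(x)|\le C|\sup_{B(x,R)}u|$. This is Labutin's potential estimate \cite{Lab02}
for the zero measure; see also \cite{TW02}. In both results $C$ depends only on
$d$.

\begin{lemma}\label{lem:liouville}
There is $\eps=\eps(d)\in(0,\frac12)$ with the following property. Let $G$ be
constant, and let $\zeta$ be $k$-convex on $\R^d$ with $\mu_k[\zeta]=0$ and
$\fint_{B_R}|\zeta|=O(R^\eps)$ as $R\to\infty$. Then $\zeta$ is constant.
\end{lemma}

\begin{proof}
We may assume $G=I$. For $k>d/2$ take $\eps<a$. For $k\le d/2$, apply Labutin's
estimate to $\zeta-\sup_{B_{7R}}\zeta$ on $B(x,6R)$, for $x\in B_1$ and $R\ge1$.
It shows that $f(R)=\sup_{B_R}\zeta-\inf_{B_1}\zeta$ is finite and that
$f(7R)\le C(f(7R)-f(R))$. Since $f(R)=O(R^\eps)$ by \eqref{eq:harnack}, $f$
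vanishes if $\eps$ is small. So the subharmonic function $\zeta$ attains its
maximum.
\end{proof}

This value of $\eps$ is fixed from now on.

\section{The area measure of a maximum}\label{sec:max}

In this section we prove Theorem~\ref{thm:max}, which is a local statement. After
a rescaling and the subtraction of a constant in the chart, $u$ and $v$ are
$k$-convex and at most $-2$ near $\overline{B_{10}}$, and we need the inequality
on $B_1$. Choose smooth $k$-convex functions $u_n\downarrow u$ and
$v_n\downarrow v$ on $B_{10}$, with $u_n,v_n\le-1$. Put
\[
w=\max(u,v),\qquad z=u+v,\qquad z_n=u_n+v_n,\qquad Z=\{x\in B_1:z(x)=-\infty\}.
\]

\subsection{Away from the poles}

\begin{lemma}\label{lem:finite}
$\mu_k[w]\ge\mu_k[u]\wedge\mu_k[v]$ on $B_1\setminus Z$.
\end{lemma}

\begin{proof}
Push $s_k(u_n)\dd x$ forward by $x\mapsto(x,e^{u_n(x)},e^{v_n(x)})$, and let
$\Lambda$ be a subsequential weak limit on $B_1\times[0,1]^2$, with coordinates
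$(x,a,b)$. Its first marginal is $\mu_k[u]$. As the sequences decrease,
$b\le e^{v_m(x)}$ on the support of $\Lambda$ for every $m$. So $b\le e^{v(x)}$
there.

For $\eta\in C_c^\infty(B_1)$ we have
\[
D^2(\eta^2e^{v_n})=e^{v_n}\big(\eta^2D^2v_n+(\eta Dv_n+2D\eta)^{\otimes2}
-2D\eta\otimes D\eta+2\eta D^2\eta\big).
\]
The first two terms lie in $\C_k$. So for $m>n$, \eqref{eq:parts} gives
\[
\int\eta^2e^{v_n}\big(s_k(u_n)-s_k(u_m)\big)\ge-C\int_{B_1}(u_n-u_m)\,s_{k-1}(u_n+u_m).
\]
Let $m\to\infty$ and then $n\to\infty$. By Lemma~\ref{lem:small},
$\int\eta^2b\,\dd\Lambda\ge\int\eta^2e^v\,\dd\mu_k[u]$. Hence $b=e^{v(x)}$ for
$\Lambda$-almost every point, and in the same way $a=e^{u(x)}$. It follows that
$f(u_n,v_n)s_k(u_n)\dd x\to f(u,v)\mu_k[u]$ for every $f\in C_c(\R^2)$, where
$f(u,v)=0$ on $Z$.

Let $t\in\R$, and let $0\le f\le1$ have compact support in $\{(p,p'):p>p'+t\}$.
For large $n$ we have $s_k(\max_{1/n}(u_n,v_n+t))\ge f(u_n,v_n)s_k(u_n)$.
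Therefore $\mu_k[\max(u,v+t)]\ge\mu_k[u]$ on $\{u>v+t\}\setminus Z$. By symmetry
this measure is at least $\mu_k[v]$ on $\{u<v+t\}\setminus Z$. For all but
countably many $t$, the set $\{u=v+t\}\setminus Z$ is $\mu_k[u]$-null, and then
$\mu_k[\max(u,v+t)]\ge\mathbf 1_{B_1\setminus Z}(\mu_k[u]\wedge\mu_k[v])$. Let
$t\to0$ along such values.
\end{proof}

\subsection{The energy of the quotient}

Let $\rho_n=u_n/z_n\in(0,1)$ and
$\xi_n=z_nD\rho_n=(1-\rho_n)Du_n-\rho_nDv_n$. The function
$\Phi_n=u_nv_n/z_n$ satisfies
\begin{equation}\label{eq:Phi}
D^2\Phi_n=(1-\rho_n)^2D^2u_n+\rho_n^2D^2v_n+\frac2{|z_n|}\,\xi_n\otimes\xi_n .
\end{equation}
So it is $k$-convex, and $|\Phi_n|\le|u_n|$. By Lemma~\ref{lem:int}, the functions
\[
e_n=\frac{T_{k-1}(z_n)\xi_n\cdot\xi_n}{|z_n|}\le s_k(\Phi_n+z_n)
\]
are bounded in $L^1(B_5)$. Push $e_n\dd y$ forward by
$y\mapsto(y,\log|z_n(y)|)$. Along a subsequence these measures converge, against
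compactly supported test functions, to a \emph{finite} measure $e$ on
$B_5\times\R$.

\subsection{Choice of scales}

For $x\in B_1$ and $r_j=2^{-j}$ define
\[
m_j=-\sup_{B(x,r_j)}u-\sup_{B(x,r_j)}v,\qquad \ell_j=\log m_j,\qquad
o_j=m_j-m_{j-1},\qquad b_j=\ell_j-\ell_{j-1}.
\]
We write $m_j(x)$, and so on, when the centre matters. The sequence $m_j$ is
nondecreasing, $|z|\ge m_j$ on $B(x,r_j)$, and $m_j\to\infty$ if $x\in Z$. For
$j\ge0$, apply \eqref{eq:harnack} to $u$, $v$, and to these functions minus their
suprema on $B(x,r_{j-1})$. This gives $m_j\le Cm_{j-1}$ and
\begin{equation}\label{eq:osc}
\fint_{B(x,r_j)}\Big(\big|u-\sup_{B(x,r_{j-1})}u\big|+\big|v-\sup_{B(x,r_{j-1})}v\big|\Big)\le Co_j .
\end{equation}
In particular $o_{j+1}\le Co_j$. Since $o_j/m_j=1-e^{-b_j}$ and $b_j\le C$,
\begin{equation}\label{eq:b}
C^{-1}b_j\le o_j/m_j\le b_j,\qquad b_{j+1}\le Cb_j .
\end{equation}
Let $\nu=\mu_k[z]$. By \eqref{eq:scaled} and \eqref{eq:osc},
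\begin{equation}\label{eq:nu}
\nu(B(x,r_{j+1}))\le Cr_j^{d-2k}o_j^k .
\end{equation}

Call $j$ a \emph{record} at $x$ if $b_j>0$ and $2^{\eps i}b_i\le2^{\eps j}b_j$ for
$0\le i\le j$. In that case
\begin{equation}\label{eq:record}
b_{j-i}\le2^{\eps i}b_j,\qquad o_{j-i}\le C2^{\eps i}o_j\qquad(0\le i\le j).
\end{equation}
If $x\in Z$, then $\sum b_j=\infty$, so there are infinitely many records. If
$j<j'$ are consecutive records, then $b_i\le2^{-\eps(i-j)}b_j$ for $j\le i<j'$,
and $b_{j'}\le Cb_{j'-1}$. Hence $\ell_{j'}\le\ell_j+C_0b_j$ for a constant $C_0$.
So for $x\in Z$ and any $j_1$,
\begin{equation}\label{eq:cover}
\text{the intervals $[\ell_j,\ell_j+C_0b_j]$, with $j\ge j_1$ a record, cover a half-line.}
\end{equation}

For integers $N\ge1$ and $j\ge N+3$, consider the box
\[
\Pi_N(x,j)=\overline{B(x,r_{j-N})}\times[\ell_{j-N-1},\ \ell_j+Nb_j].
\]

\begin{lemma}\label{lem:scales}
For $\nu$-almost every $x\in Z$ and every $N$, there are arbitrarily large records
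$j$ at $x$ such that
\begin{equation}\label{eq:good}
e(\Pi_N(x,j))\le N^{-1}\,b_j\,r_j^{d-2k}o_j^k .
\end{equation}
\end{lemma}

\begin{proof}
Fix $N$ and $j_1\ge N+3$. Let $E$ be the set of $x\in Z$ at which \eqref{eq:good}
fails for all records $j\ge j_1$. It suffices to show that $E$ is $\nu$-null.

Consider the boxes $\Pi_N(x,j)$ with $x\in E$ and $j\ge j_1$ a record at $x$.
Select a maximal disjoint family among those with $j=j_1$, enlarge it to a
maximal disjoint family among those with $j\le j_1+1$, and so on. The selected
boxes have positive $e$-measure, so there are countably many. Each box
$\Pi_N(x',j')$ under consideration meets a selected box $\Pi_N(x,j)$ with
$j\le j'$. Then $|x-x'|\le r_{j-N-1}$, so
$B(x',r_{j'-N-2})\subset B(x,r_{j-N-3})$. Using \eqref{eq:record}, this inclusion,
and the fact that the two boxes meet, we find
\[
\ell_j(x)-C_Nb_j(x)\le\ell_{j-N-3}(x)\le\ell_{j'-N-2}(x')\le\ell_{j'-N-1}(x')\le\ell_j(x)+Nb_j(x).
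\]
Thus $b_{j'-N-1}(x')\le C_Nb_j(x)$. By \eqref{eq:b} a bound of the same form holds
for $b_i(x')$ when $j'-N-1\le i\le j'$. Consequently the interval
$[\ell_{j'}(x'),\ell_{j'}(x')+C_0b_{j'}(x')]$ lies within distance $C_Nb_j(x)$ of
$\ell_j(x)$.

A half-line has infinite length. So by \eqref{eq:cover} the function
\[
\sum_{\text{selected }(x,j)}b_j(x)\,\mathbf 1_{B(x,r_{j-N-2})}
\]
is infinite at every $x'\in E$. By \eqref{eq:nu}, \eqref{eq:record} and the
failure of \eqref{eq:good}, its integral with respect to $\nu$ is at most
\[
C_N\sum b_j(x)\,r_j^{d-2k}o_j(x)^k\le C_NN\sum e(\Pi_N(x,j))<\infty.\qedhere
\]
\end{proof}

\subsection{Blow-up at a pole}\label{sub:blow}

\begin{proposition}\label{prop:polar}
For $\nu$-almost every $x\in Z$ there is $c\in[0,1]$ such that
\[
\frac{\dd\mu_k[u]}{\dd\nu}(x)=c^k,\qquad\frac{\dd\mu_k[v]}{\dd\nu}(x)=(1-c)^k,\qquad
\frac{\dd\mu_k[w]}{\dd\nu}(x)=\min(c,1-c)^k .
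\]
\end{proposition}

\begin{proof}
By the Besicovitch differentiation theorem, the three densities are almost
everywhere limits of ratios of measures of balls centred at $x$. Fix such a point
$x\in Z$ at which Lemma~\ref{lem:scales} also holds.

For each $N$ choose a record $j=j(N)\ge2N+3$ satisfying \eqref{eq:good}. Then
choose $n=n(N)$ so large that:
\begin{itemize}
\item $\|u_n-u\|_{L^1}+\|v_n-v\|_{L^1}\le r_j^do_j/N$;
\item $|z_n|\ge\frac12m_{i-1}$ on $B(x,r_i)$ for $0\le i\le j$;
\item the integral of $e_n$ over $B(x,r_{j-N})\cap\{\log|z_n|\le\ell_j+Nb_j\}$ is at
most $2N^{-1}b_jr_j^{d-2k}o_j^k$.
\end{itemize}
The second condition can be met because $\sup z_n\to\sup z$ on each compact set.
For the same reason $e$ has no mass over $\overline{B(x,r_{j-N})}$ below the level
$\ell_{j-N-1}$, so the third condition follows from \eqref{eq:good}.

Omitting the index $N$, put
\[
\tilde u(y)=\frac{u_n(x+r_jy)}{o_j},\qquad\tilde v(y)=\frac{v_n(x+r_jy)}{o_j},\qquad
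\tilde z=\tilde u+\tilde v,\qquad\rho=\frac{\tilde u}{\tilde z},\qquad\xi=\tilde zD\rho .
\]
The functions $\tilde u,\tilde v$ are $k$-convex for $r_j^{-2}\omega(x+r_jy)$,
whose Hessian $\tilde G$ tends to the constant $G(x)$. In the rest of the proof
$s_l=s_l(\tilde z)$, $T_l=T_l(\tilde z)$, and limits are taken as $N\to\infty$. Let
\[
\alpha=o_j^{-1}\sup_{B(x,r_j)}u,\quad\beta=o_j^{-1}\sup_{B(x,r_j)}v,\quad
\kappa=-\alpha-\beta=\frac{m_j}{o_j}\ge1,\quad
\theta=\frac\kappa{|\tilde z|},\quad Y=\{|\tilde z|>\kappa+N\}.
\]

\emph{Fact 1. For each $R\ge1$ and all large $N$, we have $\theta\le C_R$ on $B_R$
and, with $C$ independent of $R$,}
\begin{align}
\fint_{B_R}\big(|\tilde u-\alpha|+|\tilde v-\beta|\big)&\le CR^\eps,\label{eq:E1}\\
\int_{B_R}\theta|\xi|^2s_{l-1}&\le CR^{d-2l+\eps(l+1)}\qquad(1\le l\le k-1).\label{eq:E2}
\end{align}
\emph{Moreover}
\begin{equation}\label{eq:E3}
\int_{B_R\setminus Y}\theta\,T_{k-1}\xi\cdot\xi\to0,\qquad
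\int_{B_R\cap Y}(1+|\xi|)^{k-l}s_l\to0\quad(0\le l\le k-1).
\end{equation}

We may take $R=2^i$. Estimate \eqref{eq:E1} follows from \eqref{eq:osc} and
\eqref{eq:record}. On $B_R$ we have $\theta\le2m_j/m_{j-i-1}\le C_R$. Let
$a=o_{j-i-1}/o_j$. Since $|\xi|\le|D\tilde u|+|D\tilde v|$, \eqref{eq:scaled} and
\eqref{eq:osc} bound the left side of \eqref{eq:E2} by
\[
C\,\frac{m_j}{m_{j-i-1}}\,R^{d-2l}a^{l+1}+o(1).
\]
By \eqref{eq:b} and \eqref{eq:record}, $a\le CR^\eps$ and
$a\,m_j/m_{j-i-1}\le Cb_{j-i-1}/b_j\le CR^\eps$. This proves \eqref{eq:E2}.

Next, $1\le\kappa b_j\le C$, so $\kappa+N\le\kappa e^{Nb_j}$. After rescaling, the
third condition on $n$ therefore bounds the first integral in \eqref{eq:E3} by
$2\kappa b_j/N$. Finally apply Lemma~\ref{lem:int} to $\tilde u-\alpha$,
$\tilde v-\beta$ and $\tilde z+\kappa$. It gives $\int_{B_R\cap Y}s_l\le C_R/N$ and
$\int_{B_R}(1+|\xi|)^{k-l+1/d}s_l\le C_R$. H\"older's inequality gives the second
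limit.

\medskip
\emph{Fact 2. For each $R\ge1$, $\int_{B_R}\theta|\xi|^2\to0$.}

In this step only, make a linear change of variable so that $G(x)=I$. This
affects only the constants in Fact~1. Let $1\le l\le k-1$ and assume that
\begin{equation}\label{eq:Pl}
\int_{B_R\setminus Y}\theta\,T_l\xi\cdot\xi\to0\quad\text{for all }R .
\end{equation}
We will show that $\int_{B_R}\theta\,T_{l-1}\xi\cdot\xi\to0$ for all $R$. As
\eqref{eq:Pl} holds for $l=k-1$ and $T_0$ is uniformly positive, Fact~2 then
follows by descending induction.

Let $A=D^2\tilde z$ and consider the nonnegative matrix
\[
\Sigma=\theta\,T(\xi\otimes\xi,A[l-1]),\qquad
\Sigma:\tilde G=\theta\,T_{l-1}\xi\cdot\xi\le C\theta|\xi|^2s_{l-1}.
\]
The matrices $T'=T(D^2\tilde u,A[l-1])$ and $T''=T(D^2\tilde v,A[l-1])$ are
nonnegative and divergence free, with sum $T_l$. By \eqref{eq:Phi}, the matrix
$(1-\rho)^2T'+\rho^2T''+\frac2\kappa\Sigma$ is divergence free as well. Since
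$\kappa D\rho=-\theta\xi$, we get
\[
\dive\Sigma=\theta\,\big(\rho T''-(1-\rho)T'\big)\xi,\qquad
|\dive\Sigma|\le C\theta\,(T_l\xi\cdot\xi)^{1/2}s_l^{1/2}\le C\theta|\xi|s_l .
\]
Off $Y$ use the first bound, the Cauchy--Schwarz inequality and \eqref{eq:Pl}. On
$Y$ use the second bound and \eqref{eq:E3}. This gives
\begin{equation}\label{eq:div}
\dive\Sigma\to0\quad\text{in }L^1_\loc .
\end{equation}
With $\hat y=y/|y|$, we also have
\begin{equation}\label{eq:dim}
\big((d-l)\,\Sigma\hat y\cdot\hat y-\tr\Sigma\big)_+\to0\quad\text{in }L^1_\loc .
\end{equation}
Indeed $\int_{B_R\cap Y}\tr\Sigma\to0$ by \eqref{eq:E3}, because $k-(l-1)\ge2$. Off
$Y$, Lemma~\ref{lem:alg}(b) and the convergence $\tilde G\to I$ bound the
function in \eqref{eq:dim} by
\[
o(1)\tr\Sigma+C\delta\,\theta(s_{l-2}+s_{l-1})|\xi|^2+C_\delta\,\theta\,T_l\xi\cdot\xi .
\]
By \eqref{eq:E2} and \eqref{eq:Pl}, the upper limit of its integral over
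$B_R\setminus Y$ is at most $C_R\delta$, and $\delta$ is arbitrary.

Now let $R<R'$ and $f(t)=(\max(t,R)^{l-d}-R'^{\,l-d})_+$. Testing \eqref{eq:div}
with the Lipschitz field $f(|y|)y$, we find that
\[
R^{l-d}\int_{B_R}\tr\Sigma-R'^{\,l-d}\int_{B_{R'}}\tr\Sigma
+\int_{B_{R'}\setminus B_R}|y|^{l-d}\big(\tr\Sigma-(d-l)\Sigma\hat y\cdot\hat y\big)
\]
tends to $0$. By \eqref{eq:dim} and \eqref{eq:E2},
\[
\limsup R^{l-d}\int_{B_R}\tr\Sigma\le\limsup R'^{\,l-d}\int_{B_{R'}}\tr\Sigma
\le CR'^{\,-l+\eps(l+1)} .
\]
The exponent is negative because $\eps<\frac12$. Letting $R'\to\infty$ completes
the induction step.

\medskip
\emph{End of the proof.} The functions $1/\theta\le1+|\tilde z+\kappa|$ are
bounded in $L^1_\loc$. So Fact~2 gives $\xi\to0$ in $L^1_\loc$. As
$|D\rho|\le\theta|\xi|$, along a subsequence $\rho$ tends in $L^1_\loc$ to a
constant $c\in[0,1]$. We may also assume that $\tilde u-\alpha\to u_\infty$ and
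$\tilde v-\beta\to v_\infty$ in $L^1_\loc(\R^d)$. Put $\zeta=u_\infty+v_\infty$.

The functions $\tilde u$, $\tilde v$ and $\max(\tilde u,\tilde v)$ have the form
$\tilde z\,\varphi(\rho)$, where $\varphi(t)$ is $t$, $1-t$ and $\min(t,1-t)$
respectively. In each case
\[
\big|D(\tilde z\varphi(\rho))-\varphi(c)D\tilde z\big|\le|\xi|+|\rho-c|\,|D\tilde z| ,
\]
and this tends to $0$ in $L^1_\loc$ since $D\tilde z$ is bounded in $L^2_\loc$. So,
after subtracting constants, the three functions converge to $\varphi(c)\zeta$.
By the first condition on $n$, the rescalings of $u$, $v$ and $w$ themselves have
the same limits. By Proposition~\ref{prop:weak}(b),
\[
o_j^{-k}r_j^{2k-d}\,\nu(x+r_j\,\cdot)\to\mu_k[\zeta],
\]
and the same rescalings of $\mu_k[u]$, $\mu_k[v]$ and $\mu_k[w]$ converge to the
corresponding measures $\varphi(c)^k\mu_k[\zeta]$.

It remains to see that $\mu_k[\zeta]\ne0$. The rescalings of $u$ and $v$, minus
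$\alpha$ and $\beta$, are nonpositive on $B_1$, and their suprema on $B_2$ add up
to $1$. If $u_\infty$ and $v_\infty$ were both constant, they would be
nonpositive, and the first inequality of \eqref{eq:harnack} would force those
suprema to tend to $0$. So one of them is not constant, and neither is $\zeta$.
By \eqref{eq:E1} and Lemma~\ref{lem:liouville}, $\mu_k[\zeta]\neq0$. Choose $R$
with $\mu_k[\zeta](B_R)>0$ and $\mu_k[\zeta](\partial B_R)=0$, and compute the
three densities along the balls $B(x,Rr_j)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:max}]
We have $\mu_k[u]\le\nu$ and $\mu_k[v]\le\nu$. So by Proposition~\ref{prop:polar},
on $Z$ the measure $\mu_k[u]\wedge\mu_k[v]$ is the part of $\mu_k[w]$ that is
absolutely continuous with respect to $\nu$. The complement of $Z$ is covered by
Lemma~\ref{lem:finite}. In the hyperbolic case multiply by $\lambda$.
\end{proof}

\section{Equivariant $k$-convex functions}\label{sec:equiv}

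By Selberg's lemma $\Gamma$ has a torsion-free normal subgroup of finite index.
If Theorem~\ref{thm:main} holds for that subgroup, uniqueness shows that the
solution for a $\Gamma$-invariant measure is equivariant under all of $\Gamma$.
So we assume that $M=\Hy^d/\Gamma$ is a closed manifold. Functions are now
defined on $\Hy^d$, and we drop the bars.

The operator $W$ vanishes on restrictions of linear forms, so $S_k$ of an
equivariant function is a measure on $M$. Take $\chi\in C_c^\infty(\Hy^d)$ with
$\sum_\gamma\chi\circ\gamma^{-1}=1$. The function
$\sum_\gamma\chi(\gamma^{-1}x)\langle\tau_\gamma,x\rangle_-$ is smooth and
equivariant. Subtracting a large constant, we obtain a smooth equivariant $h_0$
with $W(h_0)\ge0$.

\subsection{Total area and comparison}

\begin{lemma}\label{lem:total}
Let $u,v$ be equivariant and $k$-convex, let $t>0$ and let $w=\max(u,v-t)$. Then
\[
S_k(u)(M)-S_k(w)(M)\ge t^{k-1}\int_M(v-t-u)_+\,\dd\Hy^d .
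\]
\end{lemma}

\begin{proof}
In intrinsic terms, the measure $Q$ of Proposition~\ref{prop:weak}(c) is the limit
of $(w_n-u_n)T_{u_n,w_n}\dd\Hy^d$, where $T$ is now formed with $W$ and $g$ in
place of $D^2$ and $G$. It satisfies
\[
\int\eta\,\dd(S_k(w)-S_k(u))=\int W(\eta):\dd Q,\qquad g:Q\ge t^{k-1}(w-u)\,\dd\Hy^d .
\]
It does not depend on the local approximations, and it does not change if the
same linear form is added to $u$ and $w$. So it descends to $M$. Sum the identity
over a partition of unity of $M$, and use $W(1)=-g$.
\end{proof}

\begin{corollary}\label{cor:comparison}
If $u,v$ are equivariant and $k$-convex and $S_k(u)\le S_k(v)$, then $u\ge v$.
\end{corollary}

\begin{proof}
For $t>0$ we have $S_k(v-t)\ge S_k(v)\ge S_k(u)$. By Theorem~\ref{thm:max},
$S_k(\max(u,v-t))\ge S_k(u)$. Lemma~\ref{lem:total} then gives $v-t\le u$.
\end{proof}

\begin{corollary}\label{cor:compact}
Every equivariant $k$-convex function $u$ satisfies $u\le h_0+C$, with $C$
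independent of $u$. A family of such functions with $S_k(u)(M)$ bounded is
precompact in $L^1_\loc$.
\end{corollary}

\begin{proof}
On $M$ we have $(\Delta-d)(u-h_0)\ge-\max\tr W(h_0)$, and the maximum principle
gives the first claim. Lemma~\ref{lem:total} with $v=h_0$ and $t=1$ gives
$\int_M(h_0-1-u)_+\le S_k(u)(M)$. So the family is bounded in $L^1_\loc$, and
Lemma~\ref{lem:int} applies.
\end{proof}

\subsection{Existence for smooth densities}

Let $F=(\sigma_k/\binom dk)^{1/k}$. It is concave and homogeneous on $\C_k$, so
$F(A+tg)\ge F(A)+t$ for $t\ge0$. Given a smooth $\psi\ge0$, a
\emph{$\psi$-subsolution} is a function that is locally an $L^1$ limit of smooth
$k$-convex functions $v$ with $F(W(v))\ge\psi$.

\begin{lemma}\label{lem:obstacle}
Let $\psi>0$, let $B\Subset B''$ be balls in $\Hy^d$, let $v$ be a smooth
$\psi$-subsolution on $B''$, and let $0\le\eta\in C_c^\infty(B)$. The largest
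$\psi$-subsolution $p\le v+\eta$ on $B''$ is locally $C^{1,1}$, and
$S_k(p)=\psi^k\dd\Hy^d$ on $\{p<v+\eta\}$.
\end{lemma}

\begin{proof}
The function $p$ exists by Lemma~\ref{lem:approx}. It satisfies $p\ge v$, with
equality off the support of $\eta$. For small $X\in\mathfrak{so}(d,1)$ define on $B$
\[
q=\tfrac12\big(p\circ e^X+p\circ e^{-X}\big)-C|X|^2 .
\]
Choose $C$ larger than the second derivatives of $\psi$ and $v+\eta$ along these
flows. Then $q$ is a $\psi$-subsolution, by concavity of $F$, and $q\le v+\eta$.
In particular $q\le p$ near $\partial B$. So $\max(p,q)$, extended by $p$, is a
competitor, and $q\le p$ on $B$.

Taking for $X$ infinitesimal translations along geodesics, we see that the second
difference quotients of $p$ along geodesics are bounded above. Thus
$\nabla^2p\le C'g$. Since $\Delta p\ge d\,p$ and $p$ is locally bounded,
$\nabla^2p$ is locally bounded.

The mollifications of $p$ converge in $W^{2,k}_\loc$. So almost everywhere
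$W(p)\in\C_k$ and $F(W(p))\ge\psi$, and $S_k(p)=F(W(p))^k\dd\Hy^d$. Suppose that
$p$ is twice differentiable at a point $x$ where $p<v+\eta$, $W(p)\in\C_k$ and
$F(W(p))>\psi$. Let $P$ be its second-order Taylor polynomial in normal
coordinates $y$ at $x$. For small $\delta$ and then small $r$, the function
$P+\delta(r^2/4-|y|^2)$ is a $\psi$-subsolution below $v+\eta$ on $\{|y|\le r\}$.
It is smaller than $p$ near $\{|y|=r\}$ and larger at $x$. Its maximum with $p$
contradicts the definition of $p$.
\end{proof}

\begin{proposition}\label{prop:smooth}
For every smooth invariant $\psi>0$ there is an equivariant $k$-convex function
$u$ with $S_k(u)=\psi^k\dd\Hy^d$.
\end{proposition}

\begin{proof}
The function $h_0-\max\psi$ is an equivariant $\psi$-subsolution. By
Corollary~\ref{cor:compact} and Lemma~\ref{lem:approx} there is a largest one,
$u$, and it is locally bounded.

Let $B'\Subset B\Subset B''$ be balls, with $B''$ embedded in $M$. Take smooth
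$\psi$-subsolutions $u_n\to u$ in $L^1(B'')$ with $|u_n|\le L$. Take
$0\le\eta\in C_c^\infty(B)$ with $\eta>2L$ on $B'$, and let $p_n$ be given by
Lemma~\ref{lem:obstacle} for $v=u_n$. The maximum principle for $\Delta-d$ gives
$p_n\le L$. So $p_n<u_n+\eta$ on $B'$, and $S_k(p_n)=\psi^k\dd\Hy^d$ there.

A subsequence of $(p_n)$ converges in $L^1$ to a $\psi$-subsolution $p\ge u$, equal
to $u$ off the support of $\eta$. Adding to $u$ all the $\Gamma$-translates of
$p-u$ gives an equivariant $\psi$-subsolution. By maximality $p=u$. By weak
continuity $S_k(u)=\psi^k\dd\Hy^d$ on $B'$, and such balls cover $\Hy^d$.
\end{proof}

\subsection{Proof of the theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose smooth $\psi_n>0$ on $M$ with $\psi_n^k\dd\Hy^d\to\mu$ weakly. By
Corollary~\ref{cor:compact}, the solutions given by Proposition~\ref{prop:smooth}
have a subsequence converging in $L^1_\loc$. The limit is equivariant and
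$k$-convex, and its area measure is $\mu$ by Proposition~\ref{prop:weak}(a).
Uniqueness and monotonicity are Corollary~\ref{cor:comparison}. The map $S_k$ is
continuous, and its inverse is continuous by Corollary~\ref{cor:compact} and
uniqueness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:euclid}]
Let $\eta=R-|x|^2/2$, with $R$ so large that $\eta\ge1$ on $O$. For $t>0$ put
$w=\max(u,v-t\eta)$. Theorem~\ref{thm:max} gives $\mu_k[w]\ge\mu_k[u]$. Outside a
compact set $w=u$, so $Q$ and $\mu_k[w]-\mu_k[u]$ have compact support. Hence
Proposition~\ref{prop:weak}(c) applies to $\eta$:
\[
0\le\int_O\eta\,\dd(\mu_k[w]-\mu_k[u])=-\int_O I:\dd Q\le-t^{k-1}\int_O(w-u).
\]
Therefore $v-t\eta\le u$. Let $t\to0$.
\end{proof}

\appendix
\section{Smooth approximation}

Let $f_\delta$ be a smooth even convex function equal to $|t|$ for $|t|\ge\delta$,
and put $\max_\delta(u,v)=\frac12(u+v+f_\delta(u-v))$. We apply this operation in
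the chart of Section~\ref{sec:measures}. The Hessian of $\max_\delta(u,v)$ is a
convex combination of $D^2u$ and $D^2v$ plus a nonnegative matrix. So
$\max_\delta$ preserves smooth $\psi$-subsolutions. Recall that the
$0$-subsolutions are the $k$-convex functions.

\begin{lemma}\label{lem:approx}
Let $O'\Subset O$ be open subsets of $\Hy^d$.
\begin{enumerate}
\item[(a)] A $\psi$-subsolution $u$ on $O$ is the limit in $L^1(O')$ of smooth
$\psi$-subsolutions. They can be taken uniformly bounded if $u$ is locally bounded.
\item[(b)] The class of $\psi$-subsolutions on $O$ is closed under $L^1_\loc$ limits,
under maxima, and under essential suprema of families locally bounded above.
\item[(c)] A $k$-convex function on $O$ is, on $O'$, the pointwise limit of a
decreasing sequence of smooth $k$-convex functions.
\end{enumerate}
For $\psi=0$ the same holds in $\R^d$.
\end{lemma}

\begin{proof}
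We use the group $\mathrm{SO}^+(d,1)$, or the group of translations in the
Euclidean case. For a smooth probability density $\chi$ supported near the
identity, put $\chi*u(x)=\int u(\gamma x)\chi(\gamma)\,\dd\gamma$. This function is
smooth because the action is transitive.

(a) If the support of $\chi$ is small, then near each point of $\overline{O'}$ the
local approximations $u_n$ of $u$ satisfy $\chi*u_n\to\chi*u$ in $C^2$. As $\C_k$
is convex and $F$ is concave, $\chi*u$ is $k$-convex and
$F(W(\chi*u))\ge\chi*\psi$. Subtract the constant $\sup_{O'}|\chi*\psi-\psi|$ and
let the support of $\chi$ shrink.

(b) Limits and maxima are handled by (a) and $\max_\delta$. An essential supremum
is an increasing limit of finite maxima.

(c) Let $U_n$ be symmetric open neighbourhoods shrinking to the identity, with
$U_{n+1}U_{n+1}\subset U_n$. Put $u^n(x)=\sup_{U_nx}u$. These functions decrease to
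$u$ by upper semicontinuity. On the open set $U_nx$ the supremum of $u$ equals its
essential supremum. So, by Fubini's theorem, $u^n$ agrees almost everywhere with
the essential supremum of the family $\{u\circ\gamma:\gamma\in U_n\}$, and it is
$k$-convex by (b). If $\chi_n$ has small support in $U_{n+1}$, then $\chi_n*u^n$
is smooth and $k$-convex on $O'$, and $u^{n+1}\le\chi_n*u^n\le u^{n-1}$. Keep the
large even values of $n$.
\end{proof}

\end{document}
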